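\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cK}{\mathcal K}
\newcommand{\cC}{\mathcal C}
\newcommand{\sT}{\mathsf T}
\newcommand{\bO}{\mathbf O}
\newcommand{\bT}{\mathbf\Theta}
\newcommand{\chem}{\mathrm{chem}}
\newcommand{\res}{\mathrm{res}}
\newcommand{\piv}{\mathrm{piv}}
\newcommand{\Bb}{\mathrm{Bb}}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\nlr}{\nleftrightarrow}

\title{Logarithmic corrections to the Alexander--Orbach conjecture\\ for long-range percolation at its upper critical dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

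\begin{document}
\maketitle

\begin{abstract}
We determine the logarithmic corrections to Alexander--Orbach behaviour for critical long-range Bernoulli percolation on $\Z^d$ at its upper critical dimension $d=3\alpha<6$. On the incipient infinite cluster, an intrinsic $n$-ball has volume of order $n^2(\log n)^{-1/8}$, and effective resistance is smaller than graph distance by a factor of order $(\log n)^{1/48}$. The $n$-step random walk has intrinsic displacement of order $n^{1/3}(\log n)^{7/144}$ and return probability of order $n^{-2/3}(\log n)^{1/36}$. The estimates are sharp up to tight random factors and require no small parameter.
\end{abstract}

\section{Introduction}

De Gennes \cite{dG} proposed to probe critical percolation clusters by running a random walk on them, and Alexander and Orbach \cite{AO} conjectured that this walk has spectral dimension $4/3$. Their prediction is now understood to describe mean-field behaviour. It was proved for high-dimensional oriented percolation by Barlow, J\'arai, Kumagai and Slade \cite{BJKS}, and for high-dimensional percolation by Kozma and Nachmias \cite{KN}; see \cite{HHH} for long-range models. Scaling limits of the cluster and the walk are now known in high dimensions \cite{BH,CCF} and on the triangular lattice \cite{DMMY}.

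At the upper critical dimension, the mean-field power laws should acquire logarithmic corrections. These have been computed for two models built from random walks: the four-dimensional random walk trace, by Shiraishi \cite{Sh}, and the four-dimensional uniform spanning tree, by Halberstam and Hutchcroft \cite{HH} (see \cite{Liu} for the scaling limit of that tree). J\'arai and Mata L\'opez \cite{JM} showed that a correction is present in the resistance of oriented branching random walk. For percolation, which is the subject of the conjecture, there are field-theoretic predictions \cite{SJ}, but we know of no theorem in the literature.

In this paper we compute the corrections for long-range Bernoulli percolation on $\Z^d$. Unlike a spanning tree, the cluster has cycles, and at the critical dimension they matter. A large cluster resembles a tree, but on each scale $r$ it contains a macroscopic cycle with probability of order $1/\log r$. These cycles accumulate over the scales and shorten different metrics by different powers of the logarithm.

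\subsection{Long-range percolation}

Fix $1\le d\le5$, put $\alpha=d/3$, and let $\|\cdot\|$ be any norm on $\mathbb R^d$. Join distinct points $x,y\in\Z^d$ by an edge with probability $1-\exp(-\beta\|x-y\|^{-d-\alpha})$, independently. We always take $\beta$ to be the critical value $\beta_c$, and write $K$ for the cluster of the origin. The model has upper critical dimension $3\alpha$ when $\alpha<2$, so it is exactly at its critical dimension. Hutchcroft \cite{H1,H3} determined the corrections to its cluster volume and connection probabilities. His results, recalled in Theorem~\ref{input}, are the only facts about the model that we quote.

The \textbf{incipient infinite cluster} $\cK$ is the local limit of $K$ conditioned on $|K|\ge n$ as $n\to\infty$. Its existence is part of Proposition~\ref{iic}. We consider three distances on a connected graph: the graph distance $D_\chem$, the effective resistance $D_\res$, and the number $D_\piv(x,y)$ of edges whose deletion separates $x$ from $y$. They satisfy $D_\piv\le D_\res\le D_\chem$.

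\subsection{Distributional asymptotic notation}

We use $\preceq$, $\succeq$ and $\asymp$ for bounds up to positive constants, which may depend on the model and on the orders of moments. Errors written $O(\cdot)$ may have either sign. Following \cite{HH}, we write $X_n=\bO(a_n)$ if $\lim_{\lambda\to\infty}\limsup_n\P(X_n>\lambda a_n)=0$. We write $X_n=\bT(a_n)$ if in addition $1/X_n=\bO(1/a_n)$.

\subsection{Statement of results}

Let $B_D(n)=\{x\in\cK:D(0,x)\le n\}$.

\begin{theorem}[Volume growth and resistance]\label{geom}
As $n\to\infty$,
\[
|B_\chem(n)|=\bT\Bigl(\frac{n^2}{(\log n)^{1/8}}\Bigr),\qquad
|B_\res(n)|=\bT\Bigl(\frac{n^2}{(\log n)^{1/12}}\Bigr),\qquad
|B_\piv(n)|=\bT(n^2).
\]
Moreover, if $Y_n$ is a uniform point of $B_\chem(n)$, then
\[
(\log n)^{1/48}\frac{D_\res(0,Y_n)}{D_\chem(0,Y_n)}
\qquad\text{and}\qquad
(\log n)^{1/16}\frac{D_\piv(0,Y_n)}{D_\chem(0,Y_n)}
\]
converge in probability to positive constants.
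\end{theorem}

Let $X$ be simple random walk on $\cK$ started at $0$, and let $\mathbf P^\cK$ be its law given $\cK$.

\begin{theorem}[Random walk asymptotics]\label{walk}
As $n\to\infty$,
\begin{align*}
&\text{Return probability:}&\mathbf P^\cK(X_{2n}=0)&=\bT\bigl(n^{-2/3}(\log n)^{1/36}\bigr),\\
&\text{Intrinsic displacement:}&D_\chem(0,X_n)&=\bT\bigl(n^{1/3}(\log n)^{7/144}\bigr),\\
&\text{Resistance displacement:}&D_\res(0,X_n)&=\bT\bigl(n^{1/3}(\log n)^{1/36}\bigr),\\
&\text{Extrinsic displacement:}&\|X_n\|&=\bT\bigl(n^{1/d}(\log n)^{17/(24d)}\bigr),\\
&\text{Range:}&|\{X_0,\dots,X_n\}|&=\bT\bigl(n^{2/3}(\log n)^{-1/36}\bigr).
\end{align*}
\end{theorem}

Both theorems come from exact asymptotics for distances at a given spatial scale. To state them, give each pair $\{x,y\}$ an independent Poisson process on $\mathbb R$ of intensity $j_t(x-y)\,dt$, where
\[
j_t(x)=\beta_c(d+\alpha)e^{-(d+\alpha)t}\,\mathbf 1(0<\|x\|\le e^t).
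\]
The first arrival on a pair is its \textbf{birth time}. Let $\omega_t$ be the set of pairs born by time $t$, and let $K_t$ be the cluster of $0$ in $\omega_t$. Then $\omega_\infty$ is the critical model, and $\omega_t$ is the model cut off at scale $r=e^t$ as in \cite{H1}.

\begin{theorem}[Distances at scale $r$]\label{dist}
Bias the law of $K_t$ by $|K_t|$, and let $Y$ be a uniform point of $K_t$. There are positive constants $A_\chem,A_\res,A_\piv$ such that, as $r=e^t\to\infty$,
\[
\left(\frac{D_\chem(0,Y)}{A_\chem r^\alpha(\log r)^{-3/16}},\
\frac{D_\res(0,Y)}{A_\res r^\alpha(\log r)^{-5/24}},\
\frac{D_\piv(0,Y)}{A_\piv r^\alpha(\log r)^{-1/4}}\right)\longrightarrow(\xi,\xi,\xi)
\]
in law, where $\xi$ is a mean-one exponential variable. Moreover, $\|Y\|=\bT(r)$.
\end{theorem}

The numbers $3/16$ and $1/4$ agree with the first-order coefficients of the dynamic and correlation-length exponents in the non-rigorous $\varepsilon$-expansion of Janssen, Oerding, van Wijland and Hilhorst \cite{JOWH}.

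We follow Hutchcroft \cite{HHier,H1,H3} in studying the flow in $t$ to second order. The main difficulty is that distance-weighted volumes are not monotone in the configuration. We therefore compute the interaction between two clusters as a \emph{measure} on their internal geometry. Reimer's inequality bounds this measure below by an explicit one, and a martingale computation shows that the two have almost the same mass. The effect of a new cycle is then an elementary calculation on a tree with four leaves, which is a rigorous version of reading one-loop diagrams as resistor networks \cite{SJ}. The passage to the walk adapts the methods of \cite{BJKS,KM}.

\begin{remark}
We do not treat nearest-neighbour percolation on $\Z^6$, where different powers of the logarithm are predicted \cite{SJ}.
\end{remark}

\section{Intrinsic distances}

In this section we prove Theorem~\ref{dist}. Throughout, $t$ is large, $r=e^t$, and $\delta>0$ is a constant that may decrease from line to line. Connections and clusters $K(v)$ refer to $\omega_t$. We usually suppress $t$, use primes for $t$-derivatives, and write $|j|=\sum_xj(x)$. Since $\omega_t$ is subcritical and of finite range, $|K_t|$ has an exponential tail. This justifies computing derivatives by summing over single arrivals. Put
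\[
\sigma_k=\E|K_t|^{k-1},\qquad \chi=\sigma_2,\qquad M=\sigma_3/\chi,\qquad V=\sigma_3/\chi^3,
\]
and let $\pi(n)=\P(|K|\ge n)$ and $\tau(x)=\P(x\in K)$ refer to the critical model.

\begin{theorem}[Hutchcroft \cite{H1,H3}]\label{input}
For $d=3\alpha<6$ there are positive constants $a_1,a_2,a_3$ such that
\[
\chi\sim a_1r^\alpha,\qquad |j|\chi\to\alpha,\qquad V\sim a_2t^{-1/2},\qquad
\sigma_k\sim(2k-5)!!\,V^{k-2}\chi^{2k-3}\quad(k\ge3)
\]
as $t\to\infty$. Moreover, $\pi(n)\sim a_3(\log n)^{1/4}n^{-1/2}$ and $\tau(x)\asymp\|x\|^{\alpha-d}$ for $x\ne0$.
\end{theorem}

We will constantly use the consequences
\[
M=V\chi^2,\qquad \sigma_k\asymp\chi M^{k-2},\qquad |j|\asymp\chi^{-1},\qquad \|j\|_\infty\asymp\chi^{-4},\qquad V^2\asymp1/t.
\]

\medskip\noindent\textbf{Backbones.}
The \textbf{backbone} $\Bb$ of connected points $x_1,\dots,x_k$ is the union of all open simple paths between them. We regard it as an abstract graph, with $k$ marked vertices and with edges labelled by their birth times. A \textbf{configuration} is such a graph together with the positions of the marked points, up to translation. Let $\mu_k$ be the expected counting measure on the configurations of $(0,x_2,\dots,x_k)$, as $x_2,\dots,x_k$ range over $K_t$. It has mass $\sigma_k$, and by translation invariance it is symmetric in the $k$ labels. We write $\mu_k(F)$ for integrals and $\|\cdot\|$ for the total variation norm of a measure.

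The backbone determines all three distances between marked points, even after two marked points are joined by a new edge. Let $D$ be any of the three distances and put
\[
D^+=D+1,\qquad W_m=\mu_2\bigl(D^+(x_1,x_2)^m\bigr),\qquad \ell=\ell^D_t=W_1/\chi.
\]
The shift makes $D^+$ additive when two disjoint graphs are joined by an edge.

\subsection{First-order estimates}

\begin{lemma}\label{crude}
Let $|\Bb|$ be the number of vertices in the backbone. Then
\[
\mu_2(|\Bb|)\le\chi^2,\qquad \mu_k(|\Bb|)\preceq\chi\sigma_k,\qquad W_m\le m!\,\chi^{m+1},\qquad \ell\succeq V\chi.
\]
\end{lemma}

\begin{proof}
Suppose that $w$ lies on a simple path from $x_1$ to $x_2$. Extend this path to a spanning tree of the cluster and split the tree at $w$. This gives two edge-disjoint trees through $w$, one containing $x_1$ and the other $x_2$, which together contain all the marked points. Translate $w$ to the origin. The BK inequality bounds the contribution by $\chi^2$ if $k=2$, and in general by a sum of terms $\sigma_{i+1}\sigma_{k-i+1}\asymp\chi\sigma_k$ with $1\le i<k$. The third bound follows from BK by choosing $m$ ordered vertices on a geodesic.

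For the last bound, consider three connected points. If no edge separates $x_3$ from both $x_1$ and $x_2$, then $x_3$ has edge-disjoint connections to them. Such triples contribute at most $\chi^2$ to $\sigma_3$. Otherwise let $e=\{w',w\}$ be the last such edge on a path from $x_3$ to $x_1$, so that $w$ has edge-disjoint connections to $x_1$ and $x_2$. Condition on the cluster $A$ of $w'$ with $e$ deleted. By BK, the sum over $x_1,x_2$ is at most
\[
\bigl(\E|K(w)\text{ off }A|\bigr)^2\le\chi\,\E|K(w)\text{ off }A|.
\]
Summing over $e$ and $x_3$ now gives $\chi\mu_2(D_\piv)$. Thus $V\chi^3\le\chi^2+\chi\mu_2(D_\piv)$.
\end{proof}

Given $K(0)=A$, the edges off $A$ are distributed as those of an independent copy $\omega'$ of $\omega_t$. Call a tuple $(v,y_2,\dots,y_b)$ that is connected in $\omega'$ \textbf{spoiled} if its backbone in $\omega'$ meets $A$. An unspoiled tuple is connected off $A$ and has the same backbone there. By translation invariance, counting over all $v\in\Z^d$,
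\begin{equation}\label{spoil}
\E[\#\text{spoiled tuples}\mid A]\le|A|\,\mu_b(|\Bb|).
\end{equation}

\begin{lemma}\label{factor}
Let $\psi\ge0$ be summable. Sum over $v$, with weight $\psi(v)$, the expected counting measure on pairs consisting of the configuration of a tuple $(0,x_2,\dots,x_a)$ in $K(0)$ and that of a tuple $(v,y_2,\dots,y_b)$ in $K(v)$, on the event $0\nlr v$. The result differs from $\psi\otimes\mu_a\otimes\mu_b$ by $O(\|\psi\|_\infty M\chi\,\sigma_a\sigma_b)$ in total variation.
\end{lemma}

\begin{proof}
Only spoiled tuples contribute to the difference. By \eqref{spoil} it is at most $2\|\psi\|_\infty\sigma_{a+1}\mu_b(|\Bb|)$.
\end{proof}

\begin{lemma}\label{moments}
We have
\begin{equation}\label{first}
(\log\chi)'=|j|\chi+O(V),\qquad(\log V)'=O(V),\qquad(\log(\ell/\chi))'=O(t^{-1/3}).
\end{equation}
Moreover, $\mu_k(D^+(x_1,x_2)^m)\preceq\ell^m\sigma_k$ and $\mu_k(\|x_1-x_2\|)\preceq r\sigma_k$ for all $k\ge2$ and $m\ge1$.
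\end{lemma}

\begin{proof}
Summing over edges that merge two clusters gives
\begin{equation}\label{volode}
\chi'=\sum_vj(v)\E[|K(0)||K(v)|;0\nlr v],\qquad
\sigma_3'=3\sum_vj(v)\E[|K(0)|^2|K(v)|;0\nlr v].
\end{equation}
The first two estimates in \eqref{first} follow from Lemma~\ref{factor}.

Jensen's inequality and Lemma~\ref{crude} give $W_m\succeq t^{-m/2}\chi^{m+1}$. Split $\mu_k((D^+)^m)=\mu_2((D^+)^m|K_t|^{k-2})$ according to whether $|K_t|\le t^\varepsilon M$. By Cauchy--Schwarz and the moment bounds, the part with $|K_t|>t^\varepsilon M$ is $O(t^{-N}\chi^{m+1}M^{k-2})$ for every $N$. Hence
\begin{equation}\label{transfer}
\mu_k((D^+)^m)\le t^{o(1)}M^{k-2}W_m.
\end{equation}

A new edge either merges two clusters or closes a cycle, so
\begin{equation}\label{Wode}
W_m'=\sum_{i=0}^m\binom miT_{i,m-i}-\Lambda_m,
\end{equation}
where
\[
T_{i,l}=\sum_vj(v)\,\E\Bigl[\sum_{x\in K(0),\,y\in K(v)}D^+(0,x)^iD^+(v,y)^l;\ 0\nlr v\Bigr]
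\]
and the contribution of cycles satisfies $0\le\Lambda_m\le\|j\|_\infty\mu_4((D^+)^m)\le t^{-1+o(1)}W_m$.

By \eqref{spoil} and \eqref{transfer}, the spoiled pairs $(v,y)$, weighted by $j(v)\sum_xD^+(0,x)^m$, have total mass at most
\[
\|j\|_\infty\chi^2\mu_3((D^+)^m)\le t^{-1/2+o(1)}W_m.
\]
Thus $T_{m,0}=T_{0,m}=(|j|\chi+O(t^{-1/3}))W_m$. Taking $m=1$ proves the last estimate in \eqref{first}.

For $0<i<m$, the unspoiled part of $T_{i,m-i}$ is at most $|j|W_iW_{m-i}$. By H\"older's inequality the spoiled part is at most $(t^{-1/3}W_m)^{i/m}T_{0,m}^{1-i/m}=o(W_m)$. If $m\ge2$ and $W_i\preceq\chi\ell^i$ for all $i<m$, it follows that
\[
W_m'\le(2\alpha+o(1))W_m+O(\chi\ell^m).
\]
Since $(\log\chi\ell^m)'\to(m+1)\alpha>2\alpha$, we get $W_m\preceq\chi\ell^m$ for all $m$ by induction.

Finally, $G(x)=\P(x\in K_t)$ satisfies $G'\le G*j*G$ by BK. Thus $U=\sum_x\|x\|_2^2G(x)$ satisfies $U'\le2|j|\chi U+O(r^2\chi)$. As $2+\alpha>2\alpha$, this gives $U\preceq r^2\chi$. The bounds for general $k$ follow by Cauchy--Schwarz.
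\end{proof}

\subsection{Approximation by trees}

Fix a small constant $a>0$, and put
\[
t_0=t-a\log t,\qquad Q_s=\int_{t_0}^sj_{s'}\,ds',\qquad\theta=|Q_t|\chi_{t_0},\qquad L=\frac1{1-\theta}.
\]
Integrating the first estimate in \eqref{first} gives
\begin{equation}\label{riccati}
1-|Q_s|\chi_{t_0}=\chi_{t_0}/\chi_s+O(V)\qquad(t_0\le s\le t).
\end{equation}
In particular $L\sim t^{a\alpha}$. By \eqref{first}, the ratios $L\chi_{t_0}/\chi$, $L\ell_{t_0}/\ell$ and $V_s/V$, for $t_0\le s\le t$, are all $1+O(t^{-1/4})$.

Let $\sT$ be a \textbf{binary tree} with $k$ labelled leaves, meaning that all its other vertices have degree three. We build a random configuration from $\sT$ as follows.
\begin{enumerate}
\item Give the edges independent variables $n_e$ with $\P(n_e=n)=\theta^n/L$ for $n\ge0$. Subdivide $e$ by $n_e$ vertices, or by $n_e+1$ vertices if $k=2$.
\item Replace each vertex of degree $m\ge2$ by an independent sample of $\mu_m/\sigma_m$ at time $t_0$, called a \textbf{piece}. Match its marked points with the incident edges.
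\item Turn each edge between two pieces into a single \textbf{new edge} joining the corresponding marked points. Its birth time and displacement are sampled independently from the law $j_s(z)\,ds/|Q_t|$ on $[t_0,t]\times\Z^d$. An edge to the leaf $i$ designates its marked point as $x_i$.
\end{enumerate}
Let $\nu_\sT$ be the law of the result. Every internal edge of $\sT$ contains a new edge, and new edges are bridges.

\begin{proposition}\label{trees}
If $a$ is small enough, then for $2\le k\le5$,
\[
\Bigl\|\mu_k-V^{k-2}\chi^{2k-3}\sum_\sT\nu_\sT\Bigr\|\preceq t^{-\delta}\sigma_k.
\]
\end{proposition}

\begin{proof}
For a partition $\{I,J\}$ of the labels into two non-empty sets, define $\mu_I\star_s\mu_J$ as follows. Take configurations with marked points $(x_I,u)$ from $\mu_{|I|+1}$ and $(x_J,v)$ from $\mu_{|J|+1}$. Join $u$ to $v$ by an edge born at time $s$, with weight $j_s(v-u)$.

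A backbone is created when an edge merges two clusters, and can change afterwards only when an edge closes a cycle. The second kind of event has total rate at most $\|j\|_\infty\sigma_{k+2}\asymp V^2\sigma_k$. Lemma~\ref{factor} therefore gives, in integrated form,
\[
\partial_s\mu_k=\sum_{\{I,J\}}\mu_I\star_s\mu_J+O(V\sigma_k),
\]
with the error measured in total variation.

The same system without errors, started from the measures $\mu_k$ at time $t_0$, has an explicit solution $\bar\mu_k$. It is the sum over all finite trees with $k$ labelled leaves and at least one other vertex. A vertex of degree $m\ge2$ carries the measure $\mu_m$ at time $t_0$, and an edge between two such vertices carries the measure $j_{s'}(z)\,ds'$ on $[t_0,s]\times\Z^d$. Indeed, differentiating in $s$ selects one edge, and cutting that edge gives a partition $\{I,J\}$. The sum converges because $\theta<1$.

Let $\epsilon(s)=\max_{k\le5}\|\mu_k-\bar\mu_k\|/\sigma_k$. As long as $\epsilon\le1$ we have $\epsilon(s)\le C\int_{t_0}^s(\epsilon+V)$, with $C$ independent of $a$. By Gr\"onwall's inequality, $\epsilon(t)\preceq Vt^{Ca}\le t^{-1/4}$ if $a$ is small.

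For $k=2$ we have $\bar\mu_2=\chi_{t_0}L\nu_\sT$. For $k\ge3$, group the trees by their shape after suppressing vertices of degree two. A shape with $E$ edges and internal degrees $m_i$ has mass
\[
L^E|Q_t|^{E-k}\prod_i\sigma_{m_i}(t_0)\asymp V^{k-2}\chi_{t_0}^{2k-3}L^E.
\]
Non-binary shapes have $E<2k-3$ and contribute $O(\sigma_k/L)$. A binary shape $\sT$ contributes exactly $V_{t_0}^{k-2}(\chi_{t_0}L)^{2k-3}\theta^{k-3}\nu_\sT$.
\end{proof}

Let $(S_n)$ be the random walk with step distribution $(Q_t/|Q_t|)*(G_{t_0}/\chi_{t_0})$. With $n_1,n_2,\dots$ independent geometric variables as above, put
\[
c(n)=\E j_t(S_n),\qquad c_m=\E c(n_1+\dots+n_m).
\]
We will never need to evaluate these. If $N=n_1+n_2+n_3$, then $\P(N+n_4=n)=\frac{n+3}{3L}\P(N=n)$, so
\begin{equation}\label{insert}
\frac1L\E[n_1c(N)]=\frac1{3L}\E[Nc(N)]=c_4+O(\|j\|_\infty/L).
\end{equation}

\begin{lemma}\label{legs}
For leaves $i\ne l$, let $n_{il}$ be the sum of $n_e$ along the path between them. Under $\nu_\sT$,
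\[
\E\bigl|D^+(x_i,x_l)-\ell n_{il}/L\bigr|\preceq t^{-\delta}\ell,\qquad\E D^+(x_i,x_l)^2\preceq\ell^2.
\]
For $3\le k\le5$, the variable $\E[j(x_i-x_l)\mid(n_e)]-c(n_{il})$ has $L^2$ norm $O(t^{-\delta}\|j\|_\infty)$.
\end{lemma}

\begin{proof}
The variable $D^+(x_i,x_l)$ is a sum of $n_{il}$ independent terms of mean $\ell_{t_0}$ and $O(1)$ further terms. All have second moment $O(\ell_{t_0}^2)$ by Lemma~\ref{moments}. This proves the first two claims.

Given $(n_e)$, the displacement $x_i-x_l$ is distributed as $S_{n_{il}}+R$. Here $R$ is an independent sum of the displacements of $O(1)$ pieces and new edges. Put $r_0=e^{t_0}$ and $\zeta=(r/r_0)^{1/3}$, so that $L\asymp\zeta^{3\alpha}$. By Lemma~\ref{moments} and the form of $Q_t$, we have $\P(\|R\|>\zeta r_0)\preceq\zeta^{-1}+\zeta^{-\alpha}$.

Each new edge has birth time $s$ with $e^s\ge\zeta^2r_0$ with probability of order $\zeta^{-2\alpha}$. Except with probability $O(\zeta^{-\alpha})$, some step of $S_{n_{il}}$ therefore contains such an edge. Given its birth time, its displacement is uniform on a punctured lattice ball of radius at least $\zeta^2r_0$. A shift of norm at most $\zeta r_0$ changes this law by $O(1/\zeta)$ in total variation. This proves the last claim in $L^1$, and hence in $L^2$ since the variable is bounded by $\|j\|_\infty$.
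\end{proof}

\subsection{The interaction between two clusters}

Let $p\in\{1,2\}$. Let $F$ be a function of the positions $x_1,\dots,x_p,v,y$ and of the backbone of $(0,x_1,\dots,x_p)$, with birth times forgotten. Define
\[
C_p(F)=\sum_{v,y}\E\Bigl[\sum_{x_1,\dots,x_p\in K(0)}F\cdot\bigl(G(y-v)-\mathbf 1(v\lr y,\ 0\nlr v)\bigr)\Bigr].
\]
Conditioning on $K(0)$ shows that $C_p$ is a positive measure. If $F\ge0$ does not depend on $v$ or $y$, then \eqref{spoil} gives
\begin{equation}\label{Ccrude}
C_1(F)\le\chi^2\mu_3(F).
\end{equation}
Label the leaves of a binary tree by $0,x_1,\dots,x_p,v,y$. Let $\mathcal T_p$ be the set of such trees in which $v$ and $y$ have a common neighbour, so that $|\mathcal T_1|=1$ and $|\mathcal T_2|=3$.

\begin{proposition}\label{interaction}
As measures on the data just described,
\[
\Bigl\|C_p-V^{p+1}\chi^{2p+3}\sum_{\sT\in\mathcal T_p}\nu_\sT\Bigr\|\preceq t^{-\delta}\sigma_{p+3}\qquad(p=1,2).
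\]
\end{proposition}

\begin{proof}
\textbf{A lower bound on the measure.}
Fix the points. Let $\mathcal A$ be the event that $0,x_1,\dots,x_p$ are connected with a prescribed backbone. Let $\mathcal B$ be the event that all $p+3$ points are connected, and that deleting some edge leaves $0,x_1,\dots,x_p$ in one cluster and $v,y$ in another.

On $\mathcal A\cap\{v\lr y,\ 0\nlr v\}$, the states of the edges touching $K(0)$ certify $\mathcal A$. On $\mathcal A\cap\mathcal B$, the states of the edges touching the side of the bridge that contains $0$ certify $\mathcal A$. In both cases an open path from $v$ to $y$ avoids these edges. Reimer's inequality \cite{Re}, applied in finite boxes and passed to the limit, gives
\[
\P(\mathcal A,\ v\lr y,\ 0\nlr v)+\P(\mathcal A\cap\mathcal B)\le\P(\mathcal A)G(y-v).
\]
Thus $C_p$ dominates the restriction of $\mu_{p+3}$ to $\mathcal B$. The event $\mathcal B$ is determined by the backbone, and it holds $\nu_\sT$-almost surely for $\sT\in\mathcal T_p$. By Proposition~\ref{trees}, $C_p$ dominates the asserted measure up to an error $O(t^{-\delta}\sigma_{p+3})$. It therefore suffices to match the total masses.

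Put $\Gamma_{pq}=\sum_v\operatorname{Cov}(|K(0)|^p,|K(v)|^q)$. The mass of $C_p$ is $\sigma_{p+3}-\Gamma_{p1}$. There are $3$ binary trees with four leaves and $15$ with five, so we must show that
\begin{equation}\label{cov}
\Gamma_{11}=(2+O(t^{-\delta}))V^2\chi^5,\qquad\Gamma_{21}=(12+O(t^{-\delta}))V^3\chi^7.
\end{equation}
(The hierarchical analogues of these asymptotics are in \cite{HHier}.) The domination just proved gives the upper bound on $\Gamma_{11}$. The BK inequality gives $\Gamma_{22}\le\sigma_6$.

\medskip\noindent\textbf{The total mass.}
Let $\mathcal F_s$ be generated by the arrivals up to time $s$. Adding the edge $\{0,b\}$ to $\omega_t$ increases $\sum_x|K(x)|^p$ by $\Delta_p$, where
\[
\Delta_1=2|K(0)||K(b)|\mathbf 1(0\nlr b),\qquad\Delta_2=\tfrac32\bigl(|K(0)|+|K(b)|\bigr)\Delta_1.
\]
For random functions of $(s,b)$, define
\[
\langle f,f^*\rangle=\frac12\int_{-\infty}^t\sum_bj_s(b)\,\E[ff^*]\,ds,
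\]
and put $H_p=\E[\Delta_p\mid\mathcal F_s]$. The martingale covariance identity for Poisson processes \cite{LP} states that the covariance of two functionals is the integral, against the intensity, of the expected product of their add-one increments conditioned on $\mathcal F_s$. Summing this identity over $v$ and using translation invariance gives $\Gamma_{pq}=\langle H_p,H_q\rangle$.

Write $\gamma=\chi_s/\chi_t$, so that $|j_s|\,ds=(1+O(V))\,d\gamma/(\chi\gamma^2)$. Take $\eta>0$ much smaller than the constant $\delta$ of Proposition~\ref{trees}. We compare $H_1$ with the $\mathcal F_s$-measurable function
\[
h=2\gamma^{-2}|K_s(0)||K_s(b)|\,\mathbf 1(0\nlr b\text{ in }\omega_s)\,\mathbf 1(\gamma\ge t^{-\eta}).
\]
Lemma~\ref{factor} at time $s$ gives
\[
\langle h,h\rangle=(1+O(V))\int2\gamma^{-4}|j_s|\sigma_3(s)^2\,ds=(2+O(t^{-\eta}))V^2\chi^5,
\]
where this and the following $s$-integrals are over the range $t^{-\eta}\le\gamma\le1$.

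Let $m_p(s)=\E[|K_s||K_t|^p]$. This is the $\mu_{p+2}$-mass of the configurations in which $x_1$ and $x_2$ are joined by edges born by time $s$. By \eqref{riccati}, the new edges along a given edge of $\sT$ are all born by time $s$ with probability $\gamma+O(t^{-\delta})$, independently for different edges of $\sT$. Proposition~\ref{trees} therefore gives
\[
m_1=V\chi^3(\gamma^2+O(t^{-\delta})),\qquad m_2=V^2\chi^5(\gamma^2+2\gamma^3+O(t^{-\delta})).
\]
Now $\langle h,H_p\rangle=\langle h,\Delta_p\rangle$. Apply Lemma~\ref{factor} at time $t$ with $\psi=j_s$. Its error and the errors in $m_p$ are magnified by at most $t^{7\eta}$. So, up to factors $1+O(t^{-\eta})$,
\begin{align*}
\langle h,H_1\rangle&=\int2\gamma^{-2}|j_s|m_1^2\,ds=2V^2\chi^5\int_0^1d\gamma=2V^2\chi^5,\\
\langle h,H_2\rangle&=\int6\gamma^{-2}|j_s|m_1m_2\,ds=6V^3\chi^7\int_0^1(1+2\gamma)\,d\gamma=12V^3\chi^7.
\end{align*}
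It follows that
\[
0\le\langle H_1-h,H_1-h\rangle=\Gamma_{11}-(2+O(t^{-\eta}))V^2\chi^5.
\]
This gives the lower bound on $\Gamma_{11}$. With the upper bound on $\Gamma_{11}$, it also shows that the middle expression is $O(t^{-\delta}V^2\chi^5)$, after decreasing $\delta$. Finally, $\Gamma_{21}=\langle h,H_2\rangle+\langle H_1-h,H_2\rangle$. By Cauchy--Schwarz and $\Gamma_{22}\preceq V^4\chi^9$, the last term is $O(t^{-\delta/2}V^3\chi^7)$. This proves \eqref{cov}.
\end{proof}

\subsection{Proof of Theorem~\ref{dist}}

Equations \eqref{volode} and \eqref{Wode} can be written exactly as
\begin{align*}
\chi'&=|j|\chi^2-C_1(j(v)),\\
\sigma_3'&=3|j|\chi\sigma_3-3C_2(j(v)),\\
W_1'&=2|j|\chi W_1-2C_1\bigl(j(v)D^+(0,x_1)\bigr)-\Lambda_1,
\end{align*}
where
\[
\Lambda_1=\tfrac12\mu_4\bigl(j(u-v)[D(x,y)-D^{uv}(x,y)]\bigr).
\]
Here the four marked points are called $x,y,u,v$, and $D^{uv}$ is the distance after the edge $\{u,v\}$ is opened.

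Propositions~\ref{trees} and~\ref{interaction} let us evaluate these terms under the measures $\nu_\sT$. For the unbounded integrands, we truncate $D^+$ at $t^{\delta/2}\ell$. Under $\mu_4$ and $\nu_\sT$, the remainder is controlled by the second moment bounds. Under $C_1$, it is smaller than the main scale by any power of $t$, by \eqref{Ccrude} and the bounds on all moments in Lemma~\ref{moments}.

Below, $\approx$ denotes equality up to $O(t^{-\delta}\|j\|_\infty)$ times the power of $V$, $\chi$ and $\ell$ displayed.

\medskip\noindent\textbf{Merging terms.}
In the tree of $\mathcal T_1$, the path from $0$ to $v$ has three edges. In the three trees of $\mathcal T_2$ it has three, four and four edges. Lemma~\ref{legs} gives
\[
C_1(j(v))\approx V^2\chi^5c_3,\qquad C_2(j(v))\approx V^3\chi^7(c_3+2c_4).
\]
In the tree of $\mathcal T_1$, the path from $0$ to $x_1$ has two edges, and exactly one of them lies on the path from $0$ to $v$. By \eqref{insert},
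\[
C_1\bigl(j(v)D^+(0,x_1)\bigr)\approx V^2\chi^5\ell\,(c_3+c_4).
\]

\medskip\noindent\textbf{The cycle term.}
If $\sT$ pairs $x$ with $y$, a bridge separates them from $u$ and $v$, and $D^{uv}(x,y)=D(x,y)$. The other two trees contribute equally. Consider the one pairing $x$ with $u$. Let $n_e,n_u,n_v$ belong to the internal edge and to the edges ending at $u$ and $v$, and let $N$ be their sum. The event $N=0$ is negligible, and outside it $u$ and $v$ are not adjacent. Put
\[
w=\tfrac12\bigl(D(x,v)+D(y,u)-D(x,u)-D(y,v)\bigr).
\]
The decrease $D(x,y)-D^{uv}(x,y)$ equals
\[
\begin{array}{ll}
|w|&\text{for }D_\piv,\\[2pt]
w^2/(D(u,v)+1)&\text{for }D_\res,\\[2pt]
\bigl(D(x,y)-1-\min\{D(x,u)+D(v,y),\,D(x,v)+D(u,y)\}\bigr)_+&\text{for }D_\chem.
\end{array}
\]
The first formula holds because $D_\piv$ is a tree pseudometric. The second is the rank-one update formula for the Laplacian. Since $|w|\le D(u,v)$, all three expressions are Lipschitz functions of the six distances. By Lemma~\ref{legs}, the decrease is $(\ell/L)N\varphi(n_e/N)$, up to an error of mean $O(t^{-\delta}\ell)$, where
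\[
\varphi_\piv(b)=b,\qquad\varphi_\res(b)=b^2,\qquad\varphi_\chem(b)=(2b-1)_+.
\]
Given $N$, the triple $(n_e,n_u,n_v)$ is a uniform composition of $N$. Hence $\E[N\varphi(n_e/N)\mid N]=\lambda_DN/3+O(1)$, where $\lambda_D=6\int_0^1\varphi(b)(1-b)\,db$. Explicitly,
\[
\lambda_\piv=1,\qquad\lambda_\res=\tfrac12,\qquad\lambda_\chem=\tfrac14.
\]
The path from $u$ to $v$ consists of exactly these three edges. Lemma~\ref{legs} and \eqref{insert} therefore give $\Lambda_1\approx\lambda_DV^2\chi^5\ell c_4$.

\medskip\noindent\textbf{Integrating the flow.}
Put $g_m=V^2\chi^4c_m$, and recall that $V^2\chi^4\|j\|_\infty\asymp1/t$. Up to errors $O(t^{-1-\delta})$, we have shown that
\begin{align*}
(\log\chi)'&=|j|\chi-g_3,\\
(\log\sigma_3)'&=3|j|\chi-3g_3-6g_4,\\
(\log W_1)'&=2|j|\chi-2g_3-(2+\lambda_D)g_4.
\end{align*}
Since $V=\sigma_3/\chi^3$ and $\ell/\chi=W_1/\chi^2$, it follows that
\[
(\log V)'=-6g_4+O(t^{-1-\delta}),\qquad(\log(\ell/\chi))'=-(2+\lambda_D)g_4+O(t^{-1-\delta}).
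\]
The errors are integrable, so $\ell/(\chi V^{(2+\lambda_D)/6})$ converges to a positive constant. By Theorem~\ref{input},
\begin{equation}\label{ell}
\ell_t^D\sim A_Dr^\alpha t^{-\kappa_D},\qquad\kappa_D=\frac{2+\lambda_D}{12}.
\end{equation}
Thus $\kappa_\chem=3/16$, $\kappa_\res=5/24$ and $\kappa_\piv=1/4$.

The configuration of $(0,Y)$ has law $\mu_2/\chi$. By Proposition~\ref{trees} and Lemma~\ref{legs}, all three ratios $D(0,Y)/\ell^D$ are approximated by the same variable $n_e/L$, which converges in law to $\xi$.

Lemma~\ref{moments} gives $\|Y\|=\bO(r)$. Integrating $G'\le G*j*G$ from $t-b$ to $t$ gives, for fixed $b$ and $\varepsilon$ and large $t$,
\[
\P(\|Y\|\le\varepsilon r)\preceq e^{-\alpha b}+e^{2\alpha b}\varepsilon^d.
\]
Taking $b$ large and then $\varepsilon$ small completes the proof.\qed

\section{Random walk}

We now transfer Theorem~\ref{dist} to the incipient infinite cluster and deduce the other two theorems. Connections now refer to the critical model.

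\subsection{The incipient infinite cluster}

Put $q_s=\int_s^\infty j_{s'}\,ds'$, so that $|q_s|\chi_s\to1$. Condition on the evolution of the cluster of $0$ up to time $s$. Pairs not touching $K_s$ are unconditioned. Every other pair $\{x,y\}$ that is not an edge of $K_s$ is born later with probability $1-e^{-q_s(x-y)}$, independently.

Thus $K\setminus K_s$ is a union of clusters of the complement of $K_s$. Exploring them in turn, their sizes are dominated by $N$ independent copies of $|K|$, where $N$ is Poisson with mean $|q_s||K_s|$. Since $\E[|K|\wedge m]\preceq m\pi(m)$, we obtain
\begin{equation}\label{rest}
\P(|K\setminus K_s|\ge m\mid K_s)\preceq|K_s|\pi(m)/\chi_s.
\end{equation}
Theorem~\ref{input} also gives $M\pi(M)\asymp\chi$, as well as $\tau(x)\preceq(1+\|x\|)^{-2\alpha}$ and hence $\tau*\tau(x)\preceq(1+\|x\|)^{-\alpha}$. Summing over balls and integrating in time,
\begin{equation}\label{conv}
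\|q_s\|_\infty\preceq\chi_s^{-4},\qquad\|q_s*\tau\|_\infty\preceq\chi_s^{-3},\qquad\|q_s*\tau*\tau\|_\infty\preceq\chi_s^{-2}.
\end{equation}

Let $\widehat\P_t$ be obtained by biasing $\P$ by $|K_t|/\chi_t$ and choosing a uniform vertex $u$ of $K_t$. The biasing does not change the conditional laws above for $s\ge t$.

\begin{lemma}\label{planted}
Under $\widehat\P_t$, let $Y$ be a uniform vertex of $K$, and compute distances and degrees in $K$. Then
\[
|K|=\bT(M),\qquad\sum_{x\in K}\deg(x)^2=\bO(M),\qquad D(0,u),\,D(0,Y)=\bT(\ell^D),\qquad\|Y\|=\bT(r).
\]
Moreover, the ratio of $D(0,Y)/\ell^D$ to $D_\chem(0,Y)/\ell^\chem$ tends to $1$ in probability.
\end{lemma}

\begin{proof}
By Theorem~\ref{input}, the moments of $|K_t|/M$ under $\widehat\P_t$ converge to those of the square of a standard Gaussian. Thus $|K_t|=\bT(M)$, and \eqref{rest} gives $|K|=\bT(M)$.

Given the edges at $0$, the size $|K|$ is dominated by one plus the sum of $\deg(0)$ independent copies of itself. The degree has all moments, so mass transport gives
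\[
\E\Bigl[\frac1{|K|}\sum_{x\in K}\deg(x)^2;\ |K|\ge m\Bigr]=\E[\deg(0)^2;\ |K|\ge m]\preceq\pi(m).
\]
On the event $|K_t|\le\lambda M$, the biasing factor is $O(\lambda/\pi(M))$. Taking $m=M/\lambda$ and using Markov's inequality proves the degree bound.

Let $s=t+b$ with $b\ge0$ fixed. Given $K_s$, the probability that some simple path between vertices of $K_s$ uses an edge outside $K_s$ is at most
\[
|K_s|^2\bigl(\|q_s\|_\infty+\|q_s*\tau*q_s\|_\infty\bigr)\preceq|K_s|^2\chi_s^{-4}=\bO(1/t).
\]
With probability tending to one, the distances in $K$ and $K_s$ therefore agree on $K_s$. Taking $b=0$, the claim about $u$ follows from Theorem~\ref{dist}.

By \eqref{rest} and $|K_s|\le|K|=\bO(M)$, the probability that $Y\notin K_s$ is arbitrarily small for large $t$ if $b$ is large. The law of $K_s$ under $\widehat\P_t$ is at most $\chi_s/\chi_t$ times its size-biased law, and this factor is bounded for fixed $b$. The claims about $Y$ now follow from Theorem~\ref{dist} at time $s$.
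\end{proof}

\begin{proposition}\label{iic}
The law of $K$ given $|K|\ge n$ converges locally to the law of an infinite, locally finite graph $\cK$. One can couple $\cK$ with a sample $(\cC_t,u_t)$ of $(K,u)$ under $\widehat\P_t$ so that, with probability tending to one as $t\to\infty$, the graph $\cC_t$ is a subgraph of $\cK$ and exactly one other edge of $\cK$ touches it. This edge joins $u_t$ to a vertex outside $\cC_t$.
\end{proposition}

\begin{proof}
Let $E_n$ be the event that some edge $\{u,v\}$ outside $K_t$, with $u\in K_t$, splits $K$ into a part $\cC\ni0$ with fewer than $n$ vertices and a part with at least $n$ vertices. Such an edge is unique. Closing it divides the probability by $e^{q_t(u-v)}-1$ and leaves $K_t$ unchanged. Conditioning on $\cC$ and summing over $u$ and $v$ gives, for every set $\mathcal A$ and every $n$,
\begin{equation}\label{dom}
\P\bigl(E_n,\ (\cC,u)\in\mathcal A\bigr)\le(1+o(1))\,\pi(n)\,\widehat\P_t\bigl((K,u)\in\mathcal A\bigr),
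\end{equation}
where $o(1)$ tends to zero as $t\to\infty$, uniformly in $n$ and $\mathcal A$. We claim that
\begin{equation}\label{bigjump}
\liminf_{n\to\infty}\P(E_n)/\pi(n)\ge1-O(V).
\end{equation}

Fix $t$ and $0<\eta<1$, and let $H$ be the largest cluster of the complement of $K_t$ that is contained in $K$. If $|K|-|H|\ge\eta n$, then either $|K_t|\ge\eta n/2$, or two of the $N$ dominating variables are at least $\eta n/(2N)$. Since $|K_t|$ and $N$ have all moments, this has probability $o(\pi(n))$. Otherwise $|K|\ge(1+\eta)n$ implies $E_n$, unless $H$ is joined to $K_t$ by at least two edges.

To bound this last possibility, mark vertices independently with probability $1/n$. The tree-graph bound \cite{AN}, applied to $v$, $v'$ and a marked vertex, gives
\[
\P(v\lr v',\ |K(v)|\ge n)\preceq\pi(n)\,(\tau*\tau)(v-v').
\]
By \eqref{conv}, the probability that $|H|\ge n$ and $H$ is joined by two edges is therefore at most a constant multiple of
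\[
\sigma_3\,|q_t|\,\|q_t*\tau*\tau\|_\infty\,\pi(n)\preceq V\pi(n).
\]
Since $\pi((1+\eta)n)/\pi(n)\to(1+\eta)^{-1/2}$, letting $\eta\downarrow0$ proves \eqref{bigjump}.

Together, \eqref{dom} and \eqref{bigjump} show that, for all large $n$, the conditional law of $(\cC,u)$ is within $o(1)$ of $\widehat\P_t$ in total variation. By Lemma~\ref{planted}, $D_\chem(0,u)\to\infty$ in probability under $\widehat\P_t$. The conditional laws of each fixed intrinsic ball therefore form a Cauchy sequence, and the limiting graph is infinite. For a given finite pair $(\cC,u)$, the asserted relation with the whole cluster is a local event. Taking a subsequential limit of the couplings as $n\to\infty$ completes the proof.
\end{proof}

On the event of Proposition~\ref{iic}, the distances in $\cK$ and $\cC_t$ agree on $\cC_t$, and $D(0,x)>D(0,u_t)$ for every $x\notin\cC_t$. The degrees agree except at $u_t$, where they differ by one. We can therefore apply Lemma~\ref{planted} to $\cC_t$ inside $\cK$.

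\subsection{Proof of Theorem~\ref{geom}}

Let $\lambda$ be large. If $\ell_t^D\sim\lambda n$, then with high probability $D(0,u_t)>n$, and so $B_D(n)\subseteq\cC_t$. If $\ell_t^D\sim n/\lambda$, then with high probability $B_D(n)$ contains half of $\cC_t$. In both cases $|\cC_t|=\bT(M_t)$. By \eqref{ell},
\[
M_t\asymp(\ell_t^D)^2\,t^{2\kappa_D-1/2},
\]
and $2\kappa_D-1/2$ equals $-1/8$, $-1/12$ and $0$ in the three cases. This proves the volume estimates.

Now take $\ell_t^\chem\sim\lambda n$. With high probability, $B_\chem(n)$ is a subset of $\cC_t$ whose density is bounded below. The last claim of Lemma~\ref{planted} therefore passes to $Y_n$. The result follows from \eqref{ell} and $t\sim\alpha^{-1}\log n$.\qed

\subsection{Proof of Theorem~\ref{walk}}

Put $\rho_t=\ell_t^\res$ and choose $t=t(n)$ so that $M_t\rho_t\sim n$. Then $t\asymp\log n$ and $r^d\asymp\chi^3\asymp nt^{17/24}$. Hence
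\begin{equation}\label{scales}
M\asymp n^{2/3}t^{-1/36},\qquad\rho_t\asymp n^{1/3}t^{1/36},\qquad\ell_t^\chem\asymp n^{1/3}t^{7/144}.
\end{equation}
Write $p_k(x,y)=\mathbf P_x^\cK(X_k=y)/\deg(y)$ and $\mathcal G_n=\sum_{k\le n}p_k(0,0)$. Let $T_y$ be the hitting time of $y$.

\medskip\noindent\textbf{Heat kernel upper bound.}
Some $y\in B_\res(\rho_t)$ satisfies $\sum_{k\le2n}p_k(0,y)\le(2n+1)/|B_\res(\rho_t)|$. Splitting the visits to $0$ at time $T_y$ and using Theorem~\ref{geom},
\[
\mathcal G_{2n}\le D_\res(0,y)+\frac{2n+1}{|B_\res(\rho_t)|}=\bO(\rho_t).
\]
Since $p_{2k}(0,0)$ is decreasing in $k$, we get $p_{2n}(0,0)\le\mathcal G_{2n}/n=\bO(1/M)$.

\medskip\noindent\textbf{Confinement.}
Let $u=u_{t+b}$ and $\cC=\cC_{t+b}$. The number of visits to $0$ before $T_u$ is geometric with mean $\deg(0)D_\res(0,u)$. The number of visits by time $n$ has mean $\deg(0)\mathcal G_n$. If $T_u\le n$, the first number is at most the second. So, for every $m>0$,
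\[
\mathbf P^\cK(T_u\le n)\le\frac m{\deg(0)D_\res(0,u)}+\frac{\deg(0)\mathcal G_n}m.
\]
Optimizing gives the bound $2(\mathcal G_n/D_\res(0,u))^{1/2}$. Since $\rho_{t+b}/\rho_t\to e^{\alpha b}$, this is small with high probability when $b$ is large. The walk then stays in $\cC$ until time $n$, and its range is $\bO(M)$.

\medskip\noindent\textbf{Heat kernel lower bound and displacement.}
Fix such a $b$. For every $S\subseteq\cC$, Cauchy--Schwarz gives
\[
\mathbf P^\cK(X_n\in S)^2\le p_{2n}(0,0)\sum_{x\in S}\deg(x)\le p_{2n}(0,0)\Bigl(|S|\sum_{x\in\cC}\deg(x)^2\Bigr)^{1/2}.
\]
Taking $S=\cC$ shows that $p_{2n}(0,0)=\bT(1/M)$. For general $S$, the right side is $\bO(1)(|S|/|\cC|)^{1/2}$. Thus $X_n$ is unlikely to lie in a subset of $\cC$ of small density. Lemma~\ref{planted} now gives $D(0,X_n)=\bT(\ell_t^D)$ and $\|X_n\|=\bT(r)$.

\medskip\noindent\textbf{Range lower bound.}
Now let $u=u_{t-b}$. The commute time identity gives
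\[
\mathbf E^\cK T_u\le D_\res(0,u)\sum_{x\in\cC_{t-b}}\deg(x)=\bO(e^{-3\alpha b}n).
\]
So $T_u\le n$ with high probability when $b$ is large. For every $y$ we have the standard bound
\[
\mathbf P^\cK(T_u<T_y)\le D_\res(0,y)/D_\res(0,u).
\]
If $\varepsilon$ is small, then with high probability the walk therefore visits half of $B_\res(\varepsilon\rho_{t-b})$ by time $n$. For fixed $b$ and $\varepsilon$, this ball has volume $\bT(M)$ by Theorem~\ref{geom}. Substituting \eqref{scales} into these estimates proves the theorem.\qed

\end{document}
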